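\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{remark}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}[1]{\mathbb{Z}/#1\mathbb{Z}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\rightsquigarrow}

\begin{document}
\title{Linearisation of subgroups of the Cremona group of the plane, in rank two and in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
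\maketitle

\begin{abstract}
Blanc proved that a finite Abelian subgroup of the plane Cremona group whose non-trivial elements fix no curve of positive genus acts on a minimal surface, with one exception. We remove the words ``finite'' and ``Abelian'': among groups of bounded degree, the exceptions form four explicit families.

We then add variables. For each $m\geq 10$ we determine, up to finitely many conjugacy classes, the finite subgroups of $\Bir(\PP^2)$ that are linearisable in $\Bir(\PP^m)$. The difficult case is a series of binary dihedral groups whose first member is known to be stably linearisable. We prove that, for each $m$, only finitely many of them lie in a connected algebraic subgroup of $\Bir(\PP^m)$.
\end{abstract}

\section{Introduction}
\subsection{The main questions and results}
We work over $\C$, unless another field is named, and write $\zeta_n=e^{2i\pi/n}$. A group of birational transformations of a rational surface is regarded as a subgroup of the Cremona group $\Bir(\PP^2)$, defined up to conjugation. Blanc \cite{Bl1} compared two properties of such a group $G$:
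\begin{center}
\begin{tabular}{rp{0.82\textwidth}}
$(F)$ & Every irreducible curve fixed pointwise by a non-trivial element of $G$ is rational.\\
$(M)$ & Some conjugate of $G$ acts biregularly on $\PP^2$ or on a Hirzebruch surface $\mathbb{F}_n$ with $n\neq 1$.
\end{tabular}
\end{center}
Property $(M)$ implies $(F)$. The main theorem of \cite{Bl1} is the converse for finite Abelian groups, with a single exception $\mathit{Cs}_{24}\cong\Z{2}\times\Z{4}$. We ask what the exceptions are for arbitrary groups, and whether they persist in Cremona groups of higher rank.

A group satisfying $(M)$ is \emph{bounded}, that is, the degrees of its elements are bounded. The following result therefore decides $(M)$ for every subgroup of $\Bir(\PP^2)$.

\begin{theo}\label{T1}
Let $G\subset\Bir(\PP^2)$ be a bounded group, for instance a finite group. Then $G$ satisfies $(F)$ if and only if it satisfies $(M)$ or is conjugate to one of the following:
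\begin{itemize}
\item[{\upshape [1]}] $\Alt_5$ or $\Sym_5$, acting on the del Pezzo surface of degree $5$;
\item[{\upshape [2]}] a group of automorphisms of the del Pezzo surface of degree $6$ which has more than $12$ elements and is transitive on the six $(-1)$-curves;
\item[{\upshape [3]}] a group $G(R,H)$ of Definition~{\upshape\ref{DefGRH}}, acting on a surface $w^2=yf(x)$;
\item[{\upshape [4]}] for an odd integer $n\geq 3$, the group $Q_n\cong\Z{n}\rtimes\Z{4}$ generated by $(x,y,w)\mapsto(\zeta_nx,y,w)$ and $(x,y,w)\mapsto(x^{-1},y,iw)$ on the surface
\[w^2=(x^n-x^{-n})(y^2-x^n-x^{-n}-2).\]
\end{itemize}
None of these groups satisfies $(M)$.
\end{theo}

The group $\mathit{Cs}_{24}$ belongs to family [3]. All finite groups of the list have even order, so $(F)$ and $(M)$ are equivalent for groups of odd order.

\subsection{Linearisation in higher rank}
We embed $\Bir(\PP^2)$ in $\Bir(\PP^m)$ by adding $m-2$ invariant variables. A group is \emph{linearisable in rank $m$} if it is conjugate in $\Bir(\PP^m)$ to a subgroup of $\GL(m,\C)$, and \emph{stably linearisable} if this holds for some $m$. A stably linearisable finite group satisfies $(F)$, by \cite{BP}. By \cite{KS}, it also satisfies the following condition, which does not depend on the smooth projective surface on which $G$ acts:
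\begin{center}
\begin{tabular}{rp{0.82\textwidth}}
$(A)$ & Every Abelian subgroup of $G$ has a fixed point.
\end{tabular}
\end{center}

\begin{theo}\label{T2}
For each $m\geq 10$ there is a {\bf finite} set $I_m$ of odd integers such that the following conditions on a finite group $G\subset\Bir(\PP^2)$ are equivalent:
\begin{itemize}
\item $G$ is linearisable in rank $m$.
\item Either $G$ satisfies $(F)$ and $(A)$ and is not conjugate to a group of family {\upshape [3]} or {\upshape [4]}, or $G$ is conjugate to $Q_n$ with $n\in I_m$.
\end{itemize}
\end{theo}

The main point is the finiteness of $I_m$. The usual obstructions do not apply to the groups $Q_n$: their Abelian subgroups are cyclic and linearisable, and Tschinkel and Zhang \cite[Proposition 6.1]{TZ} proved that $Q_3$ \emph{is} stably linearisable. We prove a stronger statement, on the analogue of $(M)$ in rank $m$.

\begin{theo}\label{T3}
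For each $m\geq2$ there is an integer $r(m)$ with the following property. Let a finite group $G$ act faithfully on a conic bundle $S\to\PP^1$ having at least $r(m)$ singular fibres, with $\Pic(S)^G$ of rank $2$. Then $G$ lies in no connected algebraic subgroup of $\Bir(\PP^m)$. This applies to $Q_n$ for all odd $n\geq r(m)$.
\end{theo}

Thus the least rank in which $Q_n$ is linearisable, if there is one, tends to infinity with $n$. We do not decide whether a given $Q_n$ with $n\geq 5$ is stably linearisable, and we do not compute $r(m)$.

\subsection{How to decide}
Given a finite group $G$, make it act minimally on a del Pezzo surface or on a conic bundle $S$. If $(K_S)^2\geq5$, then $(M)$ fails only in cases [1] and [2], and $G$ is stably linearisable exactly when $(A)$ holds; rank $10$ then suffices. If $(K_S)^2\leq4$, then $(M)$ fails, and $G$ is not stably linearisable unless it is one of the groups $Q_n$.

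\subsection{The approach}
Sections~\ref{SecFacts} to~\ref{SecDP} concern surfaces and lead to Theorem~\ref{T1}. For Theorem~\ref{T3}, we twist the action to obtain a conic bundle over a non-closed field $K$. Starting from a function field over $K$, we repeatedly pass to the base of a fibration defined by an adjoint divisor. On each base we record, with a very small coefficient, the divisors over which the original variety is not split. In Sections~\ref{SecRed} and~\ref{SecUnique} we show that the coefficients can be chosen, in terms of the dimension only, so that the end of the process is independent of all choices. For a rational variety it is a point. For the product of a projective space and a conic bundle with many singular fibres it is a curve.

\subsection{Comparison with other work}
The finite subgroups of $\Bir(\PP^2)$ are described in \cite{DI}. Those conjugate to subgroups of $\Aut(\PP^2)$ were determined in \cite{PSY}, and actions on del Pezzo surfaces are studied further in \cite{CTZ}.

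The work closest to ours is that of Prokhorov \cite{Pr}. He classified the minimal actions on del Pezzo surfaces satisfying $(F)$, and we use his result. He treated conic bundles under the stronger hypothesis that $H^1(G',\Pic(S))=0$ for all subgroups $G'$, and found there the binary dihedral actions. Theorem~\ref{T1} completes this analysis, using the description of twisting elements in \cite{Bl1}. The positive part of Theorem~\ref{T2} is a known consequence of Duncan's work \cite{Du}; compare \cite{KT}. To our knowledge, no obstruction to linearising the groups $Q_n$ in an arbitrary given rank was known.

Our proof of Theorem~\ref{T3} borrows several ideas. The use of the canonical divisor plus a fraction of the discriminant goes back to Sarkisov \cite{Sa}, and split fibres were introduced by Skorobogatov \cite{Sk}. Moving along the boundary of the pseudo-effective cone is the method of Hacon and McKernan \cite{HM}. Birkar's boundedness theorem was applied to Sarkisov links in \cite{BLZ}.

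\section{Some facts about actions on rational surfaces}\label{SecFacts}
A \emph{$G$-Mori surface} is a smooth projective rational surface $S$ with a faithful action of $G$, which is either a del Pezzo surface with $\Pic(S)^G$ of rank $1$, or an equivariant conic bundle with $\Pic(S)^G$ of rank $2$. A bounded group lies in an algebraic subgroup of $\Bir(\PP^2)$ \cite{BF}, so it has a conjugate acting on a $G$-Mori surface \cite{Bl2}.

If $G$ is finite, every equivariant birational map between $G$-Mori surfaces is a composition of elementary links. We need three consequences of their classification (\cite[Theorems 2.5 and 2.6]{Is}, \cite[Section 7]{DI}).
\begin{itemize}
\item[(L1)] A link from a surface with $K^2\leq4$ ends on a surface with $K^2\leq 4$.
\item[(L2)] A link from a del Pezzo surface of degree $d$ begins with the blow-up of an orbit of fewer than $d$ points.
\item[(L3)] If $d=6$, the link ends on a del Pezzo surface of degree $6$ with invariant Picard rank $1$, unless this orbit is a single point.
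\end{itemize}

An automorphism of a conic bundle \emph{twists} a singular fibre if it exchanges its two components. A conic bundle is a $G$-Mori surface exactly when each singular fibre is twisted by some element of $G$. The following facts are from \cite{Bl1} (Lemma 6.1; Proposition 6.5 and Corollary 6.6; Lemmas 3.12, 4.2 and 5.3).
\begin{itemize}
\item[(T1)] A twisting element is an involution if and only if it acts trivially on the base. It then twists an even number $2k$ of fibres. It fixes a double cover of the base, of genus $k-1$, branched at the corresponding points.
\item[(T2)] Let $g$ be a twisting element of finite order, acting on the base with order $n$. Then $g^n$ is an involution. Suppose that $g^n$ twists exactly two fibres and that $g$ twists another one. Then $n=2$, the element $g$ twists only one fibre, and it exchanges the two fibres twisted by $g^2$.
\item[(T3)] If a $G$-Mori conic bundle has at most three singular fibres, then $G$ satisfies $(M)$.
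\end{itemize}

\section{The two families of examples}\label{SecEx}
Let $O$ be the group of maps $y\mapsto cy^{\pm1}$ with $c\in\C^*$, and let $\sg\colon O\to\{\pm1\}$ be given by the exponent.

\begin{defi}\label{DefGRH}
Let $R\subset\PP^1$ be a set of even cardinality $r\geq4$, and let $f\in\C(x)$ have odd order exactly at the points of $R$. Let $H$ be a subgroup of $\Aut(\PP^1,R)\times O$, acting on the coordinates $(x,y)$, such that:
\begin{itemize}
\item[(i)] every element of $H$ that acts trivially on $x$ has $\sg=1$;
\item[(ii)] every point of $R$ is fixed by an element of $H$ with $\sg=-1$.
\end{itemize}
We denote by $G(R,H)$ the group of all lifts of elements of $H$ to the double cover $w^2=yf(x)$, and by $\iota$ its central involution $w\mapsto-w$.
\end{defi}

\begin{rema}\label{RemList}
By (i), $\sg$ is a character of the finite image $\overline H$ of $H$ in $\Aut(\PP^1)$. By (ii), this character is non-trivial and $\overline H$ is not cyclic. So $\overline H$ is dihedral or octahedral. It has three orbits with non-trivial stabilisers, and $\sg$ is non-trivial on the stabilisers of exactly two of them. In a suitable coordinate, the possibilities are as follows, with $k\geq2$.
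\begin{center}
\begin{tabular}{lll}
$R$ & $\overline H$ & $\sg$ on the generators\\ \hline
$\{x^{2k}=1\}$ & $\langle\zeta_kx,\,x^{-1}\rangle$ & $1,\,-1$\\
$\{x^{2k}=1\}$ & $\langle\zeta_{2k}x,\,x^{-1}\rangle$ & $\pm1,\,-1$\\
$\{x^{2k}=1\}\cup\{0,\infty\}$ & $\langle\zeta_{2k}x,\,x^{-1}\rangle$ & $-1,\,-1$\\
the orbit of size $6$, or $12$, or both & $\Sym_4$ & the signature
\end{tabular}
\end{center}
\end{rema}

\begin{lemm}\label{LemGRH}
The group $G=G(R,H)$ satisfies $(F)$ and acts on a $G$-Mori conic bundle with $r$ singular fibres. If $G$ is finite, it is not stably linearisable.
\end{lemm}
\begin{proof}
The double cover of $\PP^1\times\PP^1$ has $2r$ nodes. Resolve them, and contract the strict transforms of the $r$ fibres over $R$. This gives an equivariant conic bundle $S$ with $r$ singular fibres. The curves over $y=0$ and $y=\infty$ are disjoint sections $s,s'$, which meet different components of each singular fibre. By (ii), each singular fibre is twisted. An element fixing a curve of positive genus would act trivially on $x$. By (i), it would have the form $(x,\lambda^2y,\lambda w)$, and for $\lambda\neq1$ its only horizontal fixed curves are $s$ and $s'$. This proves $(F)$.

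Suppose that $G$ is finite and stably linearisable. There is then an equivariant rational map $V\dasharrow S$, where $V$ is a faithful representation. Blow up the subspace $V^\iota$. The exceptional divisor is irreducible, $G$-invariant and fixed pointwise by $\iota$, and the map to $S$ is defined at its generic point. Hence $S^\iota$ contains an irreducible $G$-invariant subvariety. But $S^\iota$ is the disjoint union of $s$, $s'$ and the singular points of the fibres. The group exchanges $s$ and $s'$, and fixes no point of the base by Remark~\ref{RemList}. This is a contradiction.
\end{proof}

\begin{lemm}\label{LemQn}
The group $Q_n$ satisfies $(F)$ and acts on a $Q_n$-Mori conic bundle with at least $n+2$ singular fibres.
\end{lemm}
\begin{proof}
The surface in [4] is fibred in conics over the $x$-line. Choose a $Q_n$-Mori model of this fibration. Let $g=(x^{-1},y,iw)$ and $\sigma=g^2$. The only non-trivial element acting trivially on the base is $\sigma$. Its horizontal fixed curve $C$ is parametrised by $x=t^2$, $y=t^n+t^{-n}$. So $(F)$ holds, and $g$ acts on $C$ by $t\mapsto t^{-1}$.

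Since $\sigma$ has finite order and acts trivially on the base, it acts non-trivially on every smooth fibre. Such a fibre therefore meets $C$ in two distinct points, so the fibres over $0$ and $\infty$ are singular. If the fibre over $x=-1$ were smooth, $g$ would act on it with order $4$ and would fix both fixed points of $\sigma$. However, $g$ exchanges the points $t=\pm i$. So the $n$ fibres over the orbit $\{x^n=-1\}$ are singular too.
\end{proof}

\section{Groups of automorphisms of conic bundles}\label{SecCB}
In this section $S$ is a $G$-Mori conic bundle with $r\geq4$ singular fibres, and $G$ satisfies $(F)$. We denote by $G'$ the kernel and by $\overline G$ the image of the action on the base. The kernel $G_0$ of the action on $\Pic(S)$ consists of the elements of $G'$ that twist no fibre.

\begin{prop}\label{PropExc}
If $G_0\neq1$, then $G$ is conjugate to a group $G(R,H)$.
\end{prop}
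\begin{proof}
There is a section $s$ of negative self-intersection \cite[Lemma 3.3]{Bl1}. A non-trivial element $h\in G_0$ fixes pointwise every such section, and fixes at most two sections. A twisting element leaves no section invariant. So the orbit of $s$ consists of two sections $s,s'$, which every twisting element exchanges.

The element $h$ acts on the normal bundle of $s$ by a constant. This constant is not $1$, because $h$ has exactly two fixed points on a general fibre. The fixed locus of $h$ is thus smooth along $s$, so $s\cap s'=\emptyset$.

Each singular fibre is twisted, so it has the form $A_j+A_j'$, where $A_j$ meets $s$ and $A_j'$ meets $s'$. The divisor
\[D=2s-2s'+\textstyle\sum_{j=1}^r(A_j-A_j')\]
is orthogonal to all components of fibres, hence numerically a multiple of a fibre. Elements of $G$ send $D$ to $\pm D$, and both signs occur. Therefore $D$ is numerically trivial and is the divisor of a function $y$, on which $G$ acts through $O$. The equality $D\cdot s=0$ shows that $r$ is even.

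Let $R$ be the set of points under the singular fibres, and choose $f$ as in Definition~\ref{DefGRH}. The divisor of $yf(x)$ is divisible by $2$, and $\Pic(S)$ has no torsion, so $yf(x)=w^2$ for some $w\in\C(S)$. Since $y$ has degree $2$ on the fibres, $\C(S)=\C(x,y,w)$.

Let $H$ be the image of $G$ in $\Aut(\PP^1,R)\times O$. Condition (ii) holds because each singular fibre is twisted. An element of $G'$ with $\sg=-1$ would twist all $r\geq4$ singular fibres, contrary to $(F)$ and (T1). So (i) holds.

It remains to see that $\iota\in G$. Let $g$ be a twisting element, of order $n$ on the base. By (i), we have $g^n=(x,\lambda^2y,\lambda w)$. As this commutes with $g$, we get $\lambda^4=1$. So $g$ has finite order, $g^n$ is an involution by (T2), and $g^n=\iota$.
\end{proof}

\begin{prop}\label{PropQn}
If $G_0=1$, then $G$ is conjugate to $Q_n$ for some odd $n\geq3$.
\end{prop}
\begin{proof}
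The group $G$ acts faithfully on the components of the singular fibres, so it is finite. By (T1) and $(F)$, each non-trivial element of $G'$ is an involution twisting exactly two fibres. By (T2), $G'\neq1$. As $G'$ embeds in $\PGL(2,\C(x))$, it has order $2$ or $4$. In the second case its three involutions twist three fibres in all.

In either case, some singular fibre is twisted by no element of $G'$. Let $g\in G$ twist it. By (T2), $\sigma=g^2$ is an involution of $G'$, and $g$ exchanges the two fibres twisted by $\sigma$. Suppose that $G'$ contains another involution $\rho$. Then $g\rho g^{-1}=\sigma\rho$, whence $(g\rho)^2=1$. But $g\rho$ twists a fibre and acts non-trivially on the base, contrary to (T1). So $G'=\langle\sigma\rangle$.

Put the fibres twisted by $\sigma$ over $0$ and $\infty$. We may assume that $\overline G=\langle\zeta_nx,x^{-1}\rangle$ for some $n\geq1$. This group acts on the curve $C\colon t^2=x$ fixed by $\sigma$. The involution $x\mapsto-x$ does not lift to an involution of $C$, so $n$ is odd. By (T2), $r\leq n+2$, so $n\geq3$. After replacing $x$ by $-x$ if necessary, $x\mapsto x^{-1}$ acts on $C$ by $t\mapsto t^{-1}$. With $z=x^n+x^{-n}$, we then have
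\[\C(x)^{\overline G}=\C(z),\qquad \C(C)^{\overline G}=\C(z)\bigl(\sqrt{z+2}\bigr).\]

By Tsen's theorem, $\C(S)^G=\C(z,y)$ for some $y$, and then $\C(S)^\sigma=\C(x,y)$. The image of $C$ is a point of degree $2$ of the $y$-line over $\C(z)$. We choose $y$ so that its equation is $y^2=z+2$. Thus $S$ is birational to
\[w^2=c(x)\,(y^2-z-2),\]
where the class of $c$ modulo squares is $\overline G$-invariant, and $G$ consists of all lifts of $\overline G$ that fix $y$.

For $a,b\in\C(z)$, the substitution $y\mapsto(ay+b(z+2))/(by+a)$ multiplies $y^2-z-2$ by $a^2-b^2(z+2)$, up to a square. By Tsen's theorem again, we may thus multiply $c$ by any element of $\C(z)^*$.

The set of points where $c$ has odd order is $\overline G$-invariant and has even cardinality. Multiplying $c$ by factors $z-\lambda$, we remove the free orbits from this set. Multiplying by $z-2$, we add or remove $\{0,\infty\}$ at will. The two remaining orbits $\{x^n=\pm1\}$ have odd size, so both occur or neither does. We may therefore take $c=1$ or $c=x^n-x^{-n}$. If $c=1$, the lifts of the maps $x\mapsto\zeta_n^jx^{-1}$ are involutions, contrary to $g^2=\sigma$. Hence $G=Q_n$.
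\end{proof}

\section{Actions on del Pezzo surfaces}\label{SecDP}
\begin{prop}\label{PropDP}
Let $S$ be a del Pezzo surface, and let $G\subset\Aut(S)$ satisfy $(F)$, with $\Pic(S)^G$ of rank $1$. Then $G$ satisfies $(M)$, or is conjugate to a group of family {\upshape [1]}, {\upshape [2]} or {\upshape [4]}. The finite groups of families {\upshape [1]} and {\upshape [2]} do not satisfy $(M)$.
\end{prop}
\begin{proof}
If the degree is at least $7$, then $S$ is $\PP^2$ or $\PP^1\times\PP^1$.

\emph{Degree at most $4$.} Here $G$ is finite. By \cite[Theorem 1.2 and Section 4]{Pr}, there is only one such pair. The degree is $4$, the group is $\Z{3}\rtimes\Z{4}$, and the blow-up of a fixed point is a $G$-Mori conic bundle with five singular fibres. As five is odd, Section~\ref{SecCB} shows that $G$ is conjugate to $Q_3$.

\emph{Degree $5$.} The order of $G\subset\Sym_5$ is divisible by $5$ \cite[Lemma 9.3]{Bl1}. If $G$ normalises a subgroup of order $5$, the blow-up of the two fixed points of this subgroup gives a link to $\PP^1\times\PP^1$ \cite[Section 3]{Pr}. Otherwise $G$ contains $\Alt_5$. This group has no proper subgroup of index less than $5$ and no faithful representation of dimension $2$. So all orbits have at least five points, and there is no link by (L2).

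\emph{Degree $6$.} The condition on $\Pic(S)^G$ means that $G$ is transitive on the hexagon of $(-1)$-curves. We have $\Aut(S)=T\rtimes(\Sym_3\times\Z{2})$, where the torus $T$ acts simply transitively on the complement of the hexagon. The group $G\cap T$ is invariant under the rotation of order $3$, so it cannot have order $2$. Thus $G\cap T\neq1$ if and only if $G$ has more than $12$ elements.

Suppose that $G\cap T=1$. Then $G$ has a normal subgroup of order $3$, which fixes exactly three points, all outside the hexagon. The quotient is a $2$-group, so $G$ fixes one of them. Blow it up and contract the three conics through it. We obtain a surface of degree $8$ with invariant Picard rank $1$, that is, $\PP^1\times\PP^1$.

Suppose that $G$ is finite with more than $12$ elements. On any $G$-Mori del Pezzo surface of degree $6$, it meets the torus non-trivially and is transitive on the hexagon, so it has no fixed point. By (L3), it does not satisfy $(M)$.
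\end{proof}

\begin{rema}
In particular the group $\Sym_3\times\Z{2}$ of \cite[Lemma 11.3]{Bl1} satisfies $(M)$, contrary to what is stated there, although it is not conjugate to a subgroup of $\Aut(\PP^2)$.
\end{rema}

\section{Non-split divisors and reductions}\label{SecRed}
In this section and the next, $K$ is a field of characteristic $0$ and $L$ is the function field of a geometrically integral $K$-variety of dimension $m$. A \emph{base} is a field $E$ with $K\subset E\subset L$ which is algebraically closed in $L$. Its dimension is its transcendence degree over $K$.

\begin{defi}
A divisorial valuation $v$ of a base $E$, trivial on $K$, is \emph{split} if it extends to a discrete valuation $w$ of $L$, with ramification index $1$, such that the residue field of $v$ is algebraically closed in that of $w$.

If $X$ is a normal projective model of $E$, we denote by $\Delta_X$ the sum of its non-split prime divisors. The model is \emph{good} if $X$ is smooth and $\Delta_X$ has simple normal crossings. We use the same terms for models of $E$ over a smaller base $k\subset E$.
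\end{defi}

The sum $\Delta_X$ is finite, because a model of $L$ is smooth with geometrically integral fibres over a dense open subset of $X$. By resolution of singularities, any two models are dominated by a good one. The definition also gives the following transitivity.

\begin{lemm}\label{LemTrans}
Let $U\to U'$ be a smooth surjective morphism with geometrically integral fibres, where $U$ and $U'$ are smooth open subsets of models of bases $E\supset E'$. If all prime divisors of $U$ are split, then so are all prime divisors of $U'$.
\end{lemm}
\begin{proof}
The preimage of a prime divisor $D'$ is a prime divisor $D$ of multiplicity $1$, and the function field of $D'$ is algebraically closed in that of $D$. A valuation of $L$ showing that $D$ is split does the same for $D'$.
\end{proof}

The \emph{Iitaka field} of a $\Q$-effective divisor $D$ is the field generated over the ground field by the ratios of sections of multiples of $D$. It is algebraically closed in the function field. We fix rational numbers
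\[0<\eps_1\leq\eps_2\leq\dots\leq\eps_m=1/3,\]
to be chosen in Section~\ref{SecUnique}.

\begin{defi}
Let $E$ be a base of dimension $j\geq1$. We write $E\red E'$ if there are a good model $X$ of $E$ over $K$ and an ample $\Q$-divisor $A$ on $X$ such that $K_X+\eps_j\Delta_X+A$ is $\Q$-effective, is not big, and has Iitaka field $E'$.

Then $E'$ is a base of smaller dimension. We say that $E$ \emph{reduces to} $E''$ if $E''$ is obtained from $E$ by zero or more such steps. A base is \emph{final} if no step starts from it.
\end{defi}

\begin{lemm}\label{LemModels}
Let $E$ be a base of dimension $j$.
\begin{enumerate}
\item A step $E\red E'$ obtained on a good model $X$ can be obtained on every good model that dominates $X$.
\item Let $B$ be a good model of $E$ over a base $k\subset E$, and let $A$ be an ample $\Q$-divisor on $B$. If $K_B+\eps_j\Delta_B+A$ is $\Q$-effective with Iitaka field $E'\neq E$, then $E\red E'$.
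\end{enumerate}
\end{lemm}
\begin{proof}
1. Let $p\colon X'\to X$ be the morphism. Since $\eps_j<1/2$, the pair $(X,\eps_j\Delta_X)$ is terminal. Hence
\[K_{X'}+\eps_j\Delta_{X'}=p^*(K_X+\eps_j\Delta_X)+N,\]
where $N$ is exceptional and contains each exceptional divisor with a positive coefficient. Choose a small exceptional $\Q$-divisor $0\leq N'\leq N$ such that $p^*A-N'$ is ample. With this ample divisor, the new adjoint divisor is the pull-back of the old one plus $N-N'$. Its Iitaka field is the same.

2. Let $Z$ be a projective model of $k$ over $K$. Embed $B$ by a multiple of $A$, take the closure over $Z$, and resolve without changing the generic fibre. We get a good model $X\to Z$, on which $A$ extends to a relatively ample $\Q$-divisor. Add the pull-back of a sufficiently ample divisor of $Z$. The extension of $A$ becomes ample, and the adjoint divisor has the same Iitaka field over $K$ as its restriction to $B$ has over $k$.
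\end{proof}

\section{Uniqueness of the final base}\label{SecUnique}
The aim of this section is the following result.

\begin{prop}\label{PropUnique}
The numbers $\eps_1,\dots,\eps_m$ can be chosen, depending only on $m$, so that every base reduces to exactly one final base.
\end{prop}

We say that a projective pair $(F,\Theta)$ is \emph{of type $(*)$} if its log discrepancies are at least $1/2$, the effective $\Q$-divisor $\Theta$ is big, and $K_F+\Theta\sim_\Q0$. Over an algebraically closed field of characteristic $0$, such an $F$ is of Fano type. So it is rationally connected \cite{Zh}, and $\Pic(F)$ is free of finite rank.

We use two theorems of Birkar. In each dimension, these varieties $F$ form a bounded family \cite[Corollary 1.2]{Bi2}. Moreover, $\vol(-K_F)$ has a positive lower bound in each dimension. Indeed, the anticanonical model of $F$ is a $\frac12$-lc Fano variety, on which a bounded multiple of $-K$ defines a birational map \cite[Theorem 1.2]{Bi1}.

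\begin{lemm}[Boundedness of the fibrations]\label{LemBounded}
Given $n$ and $\eps>0$, there is an integer $c$ with the following property. Let $(F,\Theta)$ be a geometrically integral pair of type $(*)$ and of dimension $n$, over a field $k$ of characteristic $0$. Let $\Delta$ be a reduced divisor with $\eps\Delta\leq\Theta$, and let $f\colon F\to B$ be a morphism with $f_*\mathcal O_F=\mathcal O_B$ and $0<\dim B<n$. Then $F$ and a birational model of $B$ embed in $\PP^c_k$ so that these two varieties, $\Delta$, and the graph of $f$ have degree at most $c$.
\end{lemm}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $n$ and $\eps$. Volumes of Weil divisors are computed on a small $\Q$-factorialisation. Put $D=-K_F$.

Over $\bar k$ there is a very ample divisor $H$ with $H^n$ and $D\cdot H^{n-1}$ bounded. The Khovanskii--Teissier inequality gives $\vol(D)\leq(D\cdot H^{n-1})^n$. Restricting sections to a general member of $|H|$, we also get, for $t>0$,
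\[\vol(D-tH)\geq\vol(D)-nt\,\vol(D|_H)\geq\vol(D)-nt\,(D\cdot H^{n-1})^{n-1}.\]
Since $\vol(D)$ is bounded below, $aD-H$ is big for some bounded $a$.

We next replace $H$ by a divisor defined over $k$. The rank of $\Pic(F_{\bar k})$ is bounded. By Minkowski's theorem, the Galois group acts on it through a group of bounded order. Let $H'$ be the sum of the conjugates of the class of $H$. Then $a'D-H'$ is big for some bounded $a'$, so $(H')^n$ and $h^0(H')$ are bounded. The system $|H'|$ defines a Severi--Brauer variety over $k$, so the multiple $h^0(H')\cdot H'$ is defined over $k$. We call this multiple $H$ from now on. It has bounded degree, and $aD-H$ is big for a new bounded $a$. The degree of $\Delta$ is at most $\eps^{-1}D\cdot H^{n-1}$. This is bounded, as $D\cdot H^{n-1}\leq(n-1)H^n+2$ by adjunction on a general curve section.

A general fibre $\Phi$ of $f$ is again of type $(*)$, with $-K_\Phi=D|_\Phi$. So its degree satisfies
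\[\vol(H|_\Phi)\leq a^{\dim\Phi}\,\vol(-K_\Phi),\]
and is bounded.

Finally, the general fibres form a dense subset of a component of the Chow variety of $F$. Indeed, a cycle close to $\Phi$ is integral and numerically equivalent to $\Phi$. It is therefore contracted by $f$, and equals a nearby fibre. This component is defined over $k$ and is birational to $B$, and its incidence variety is the graph of $f$. Since $F$ and $\Phi$ have bounded degree, the Chow variety and the incidence variety are defined by equations of bounded degree in projective spaces of bounded dimension. The lemma follows.
\end{proof}

\begin{lemm}[Towers in bounded families]\label{LemTower}
Given $c$, there is $\delta>0$ with the following property. Let $k$ have characteristic $0$, and let $F,B\subset\PP^c_k$ be geometrically integral, with $B$ rationally connected. Let $\Delta\subset F$ be a reduced divisor, and let $f\colon F\dasharrow B$ be dominant with geometrically integral generic fibre. Suppose that $F$, $B$, $\Delta$ and the graph of $f$ have degree at most $c$.

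Then there are smooth projective varieties $B_0,\dots,B_s$, with $k(B_0)=k(B)$ and $B_s$ a point, and for each $i<s$ a simple normal crossing divisor $D_i$ and an ample $\Q$-divisor $A_i$ on $B_i$, such that:
\begin{itemize}
\item[{\upshape (a)}] $K_{B_i}+A_i$ is $\Q$-effective and not big, with Iitaka field $k(B_{i+1})$;
\item[{\upshape (b)}] $A_i-N$ is ample whenever $0\leq N\leq\delta D_i$;
\item[{\upshape (c)}] some smooth open subset of $F\setminus\Delta$ maps onto $B_i\setminus D_i$ by a smooth morphism with geometrically integral fibres.
\end{itemize}
\end{lemm}
\begin{proof}
Consider first a single datum $(F,B,\Delta,f)$. By generic smoothness, there is a smooth dense open subset of $B$ over which (c) holds. Let $(B_0,D_0)$ be a compactification of it with simple normal crossing boundary. If $\dim B_0>0$, then $K_{B_0}$ is not pseudo-effective. Multiply an ample divisor by its pseudo-effective threshold to obtain $A_0$. By \cite[Theorem D and Corollary 1.1.7]{BCHM}, this threshold is rational and $K_{B_0}+A_0$ is $\Q$-effective. The base of its Iitaka fibration is rationally connected and has smaller dimension, so we can repeat the construction. Condition (b) holds for small $\delta$.

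All the data in the statement come from the points of a constructible subset of a scheme of finite type over $\Q$, namely a finite union of products of Hilbert schemes. Carry out the construction at the generic point of an irreducible locally closed piece. It extends over a dense open subset, on which the three conditions still hold with the same $\delta$. For (c), this is generic smoothness and constructibility. After a finite base change, (b) amounts to the ampleness of finitely many divisors. For (a), we spread out a good minimal model of $K_{B_i}+A_i$, which exists after a finite base change by \cite{BCHM}, together with its morphism to the ample model and a common resolution. These identify the Iitaka field in each fibre. By Noetherian induction, finitely many values of $\delta$ suffice, and we take the smallest.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropUnique}]
We choose the constants by descending induction. Suppose that $\eps_j$ is chosen. Let $c$ be given by Lemma~\ref{LemBounded} for $\eps=\eps_j$ and all $n\leq j$, and let $\delta$ be given by Lemma~\ref{LemTower}. Choose $\eps_{j-1}\leq\min(\eps_j,\delta)$.

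Every base reduces to some final base, because the dimension drops at each step. We prove uniqueness by induction on the dimension $j$ of the base $E$. It suffices to show that if $E\red E'$ and $E\red E''$, then $E'$ and $E''$ reduce to the same final base.

By Lemma~\ref{LemModels}, the two steps come from ample divisors $A'$ and $A''$ on the same good model $X$. For $a,b\geq0$, put
\[D_{(a,b)}=K_X+\eps_j\Delta_X+aA'+bA''.\]
The divisor $D_{(0,0)}$ is not pseudo-effective, since $D_{(1,0)}$ is not big. Each ray of the quadrant thus contains exactly one point where $D_{(a,b)}$ is pseudo-effective but not big. These points form a path $\gamma$ from $(1,0)$ to $(0,1)$.

Choose a compact rational polygon in the quadrant, not containing the origin, which is a neighbourhood of $\gamma$ in the quadrant. We apply the finiteness of ample models (\cite[Corollary 1.1.5]{BCHM}, \cite[Theorem 3.3]{HM}). It says that the pseudo-effective part of this polygon is a rational polygon, and has a finite rational triangulation such that the ample model is constant on the relative interior of each cell. These models are defined over $K$, since they are the $\mathrm{Proj}$ of section rings at rational points.

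In particular, $\gamma$ is a union of edges. To each of its edges and vertices is attached an Iitaka field, which is a base of dimension less than $j$. By the induction hypothesis, it is enough to prove the following assertion.

\smallskip
\emph{If $v$ is a vertex of an edge $e$ of $\gamma$, then the field $E_e$ reduces to the field $E_v$.}
\smallskip

Let $Y$ be the ample model attached to the triangle having $e$ as a side. The divisors $D$ in the interior of this triangle are big. So $X\dasharrow Y$ is a $D$-non-positive birational contraction, and the image of $D$ is ample. By linearity and continuity, the map is $D$-non-positive on the closed triangle, and the image of $D$ is nef. For rational $D$ this image is semiample, by the base-point-free theorem. We thus obtain morphisms with connected fibres
\[Y\longrightarrow Z_e\longrightarrow Z_v,\]
where $Z_e$ and $Z_v$ are the ample models, with function fields $E_e$ and $E_v$. We may assume that $E_e\neq E_v$.

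Write $D_v\sim_\Q K_X+\Theta$, where $\Theta\geq\eps_j\Delta_X$ is big, has simple normal crossings, and has coefficients at most $1/3$. Put $k=E_v$, and let $F$ be the generic fibre of $Y\to Z_v$. Log discrepancies do not decrease from $X$ to $Y$, and the image of $D_v$ is a pull-back from $Z_v$. Hence $F$, with the image of $\Theta$, is of type $(*)$. Every prime divisor of $Y$ is the image of a prime divisor of $X$, so this boundary contains $\eps_j\Delta_F$.

Let $B$ be the generic fibre of $Z_e\to Z_v$. It is rationally connected, and $k(B)=E_e$. Lemmas~\ref{LemBounded} and~\ref{LemTower} apply to $F\to B$ and $\Delta_F$, and give a tower $B_0,\dots,B_s$. By (c) and Lemma~\ref{LemTrans}, we have $\Delta_{B_i}\leq D_i$. So $B_i$ is a good model over $k$.

Let $l<j$ be the dimension of $k(B_i)$ over $K$. Then $\eps_l\leq\delta$, so $A_i-\eps_l\Delta_{B_i}$ is ample by (b). Moreover,
\[K_{B_i}+\eps_l\Delta_{B_i}+(A_i-\eps_l\Delta_{B_i})=K_{B_i}+A_i.\]
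By (a) and Lemma~\ref{LemModels}, $k(B_i)\red k(B_{i+1})$ for each $i<s$. Thus $E_e$ reduces to $k=E_v$.
\end{proof}

\begin{prop}\label{PropIrr}
Put $r(m)=\lceil2/\eps_1\rceil$, where $m\geq2$. Let $\pi\colon Z\to\PP^1_K$ be a smooth projective conic bundle surface with $\Pic(Z)$ of rank $2$ and with at least $r(m)$ geometric singular fibres. Then $Z\times\PP^{m-2}$ is not rational over $K$.
\end{prop}
\begin{proof}
Let $L=K(Z\times\PP^{m-2})$. Every divisorial valuation of $L$ is split. If $L$ were the function field of $\PP^m_K$, then taking $A=-K_{\PP^m}$ would give $L\red K$. So $K$ would be the final base of $L$.

On the other hand, choose an ample divisor $A_Z$ with $K_Z+A_Z$ ample. If $m>2$, the ample divisor $A_Z-K_{\PP^{m-2}}$ on the product gives $L\red K(Z)$. As $L$ is purely transcendental over $K(Z)$, we have $\Delta_Z=0$. For large $b$, the ample divisor $-K_Z+\pi^*\mathcal O(b)$ then gives $K(Z)\red K(\PP^1)$.

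Let $\alpha$ be the Brauer class of the generic fibre of $\pi$, and let $v$ be a closed point under a singular fibre. The two components of this fibre are conjugate, because $\Pic(Z)$ has rank $2$. So the residue of $\alpha$ at $v$ is non-trivial. If $v$ were split, this residue would remain non-trivial at the corresponding valuation of $L$. This is impossible, since $\alpha$ vanishes over $L$.

Hence $\deg\Delta_{\PP^1}\geq r(m)$, and $K_{\PP^1}+\eps_1\Delta_{\PP^1}+A$ is big for every ample $A$. Thus $K(\PP^1)$ is final. By Proposition~\ref{PropUnique}, $L$ does not reduce to $K$.
\end{proof}

\section{The results}
\begin{proof}[Proof of Theorem~\ref{T1}]
Let $G$ satisfy $(F)$, and make it act on a $G$-Mori surface. By (T3) and Propositions~\ref{PropExc}, \ref{PropQn} and~\ref{PropDP}, it satisfies $(M)$ or is conjugate to a group of the list.

Conversely, families [3] and [4] satisfy $(F)$ by Section~\ref{SecEx}, and family [1] does by \cite[Lemma 11.4]{Bl1}. On the del Pezzo surface of degree $6$, an automorphism acts on the open orbit of $T$ as a group automorphism followed by a translation. Its fixed curves are thus sides of the hexagon or closures of translates of subtori. So family [2] satisfies $(F)$.

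The finite groups of the list do not satisfy $(M)$. For [1] and [2], this is Proposition~\ref{PropDP}. For [3] and [4], it follows from (L1) and Section~\ref{SecEx}, since a conic bundle with $r\geq4$ singular fibres has $K^2=8-r\leq4$.

An infinite group of the list is in family [2] or [3]. If it satisfied $(M)$, so would its Zariski closure. In case [2], the closure contains $T$, because the rotation of order $3$ preserves no subtorus of dimension $1$. It has the form $T\rtimes P$, and contains the finite group $T[2]\rtimes P$ of family [2]. In case [3], the closure of $H$ contains all the maps $(x,cy)$. It therefore contains the finite group $H_1$ of maps $(h(x),y^{\sg(h)})$ with $h\in\overline H$, and the closure of $G$ contains $G(R,H_1)$. In both cases this contradicts the previous paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Take $r(m)$ as in Proposition~\ref{PropIrr}. By the Riemann existence theorem, $K=\C(t)$ has a Galois extension with group $G$. Let $Z$ be the corresponding twist of $S$. It is a conic bundle over a conic, which is $\PP^1_K$ by Tsen's theorem. It has at least $r(m)$ geometric singular fibres, and $\Pic(Z)$ has the same rank as $\Pic(S)^G$. So $Z\times\PP^{m-2}$ is not rational over $K$.

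Suppose that $G$ lies in a connected algebraic subgroup $\Gamma$ of $\Bir(\PP^m)$. The group $\Gamma$ is linear, and by Weil's regularisation theorem it acts biregularly on a rational variety $Y$, which we may take quasi-projective. This variety is $G$-equivariantly birational to $S\times\PP^{m-2}$, so its twist is birational to $Z\times\PP^{m-2}$. But $H^1(K,\Gamma)$ is trivial, because $K$ has cohomological dimension $1$ and $\Gamma$ is connected \cite[Theorem 1.9]{St}. The twist of $Y$ is therefore $Y_K$, which is rational over $K$. This is a contradiction.

The last assertion follows from Lemma~\ref{LemQn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $I_m$ be the set of odd $n\geq3$ such that $Q_n$ is linearisable in rank $m$. It is finite by Theorem~\ref{T3}, since $\GL(m,\C)$ is connected. A group linearisable in rank $m$ satisfies $(F)$ by \cite{BP} and $(A)$ by \cite[Proposition A.2]{KS}. It is not in family [3], by Lemma~\ref{LemGRH}. This proves one implication.

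Conversely, let $G$ satisfy $(F)$ and $(A)$ and lie outside families [3] and [4]. By Theorem~\ref{T1}, it acts on $\PP^2$, on a del Pezzo surface of degree $5$ or $6$, or on a Hirzebruch surface.

Suppose that it acts on $\mathbb F_n$ with $n\geq2$. The sections disjoint from the negative one form an affine space, so $G$ preserves one of them. Thus $G$ acts on a line bundle over $\PP^1$. Tensoring with the tangent bundle of $\PP^1$, which has a non-zero invariant rational section, changes the degree by $2$ and does not change the birational action. We thus reach degree $0$ or $1$, that is, an action on $\PP^1\times\PP^1$ or on $\PP^2$.

So $G$ acts on a surface $S$ which is $\PP^2$, $\PP^1\times\PP^1$, or a del Pezzo surface of degree $5$ or $6$. In each case $\Aut(S)$ has a faithful representation $V$ of dimension at most $8$: the adjoint representation in the first two cases, and $H^0(S,-K_S)$ in the others.

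By \cite[Theorem 1.4]{Du}, an action satisfying $(A)$ on a del Pezzo surface of degree at least $3$ is equivariantly dominated by a representation. Hence the twist of $S$ by the extension $\C(V)/\C(V)^G$ has a rational point. A del Pezzo surface of degree at least $5$ with a rational point is rational \cite{Is}. So $S\times V$ is equivariantly birational to $\C^2\times V$, with trivial action on $\C^2$.

By Hilbert's Theorem 90, $S\times V$ is also equivariantly birational to $S\times\C^{\dim V}$, with trivial action on the second factor. Therefore $G$ is linearisable in rank $2+\dim V\leq10$, and so in rank $m$.
\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[Bi1]{Bi1} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).
\bibitem[Bi2]{Bi2} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
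\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Bl1]{Bl1} J. Blanc, \emph{Linearisation of finite Abelian subgroups of the Cremona group of the plane}, Groups Geom. Dyn. 3 (2009). Numbering as in arXiv:0704.0537.
\bibitem[Bl2]{Bl2} J. Blanc, \emph{Sous-groupes alg\'ebriques du groupe de Cremona}, Transform. Groups 14 (2009).
\bibitem[BF]{BF} J. Blanc, J.-P. Furter, \emph{Topologies and structures of the Cremona groups}, Ann. of Math. 178 (2013).
\bibitem[BLZ]{BLZ} J. Blanc, S. Lamy, S. Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. 226 (2021).
\bibitem[BP]{BP} F. Bogomolov, Yu. Prokhorov, \emph{On stable conjugacy of finite subgroups of the plane Cremona group, I}, Cent. Eur. J. Math. 11 (2013).
\bibitem[CTZ]{CTZ} I. Cheltsov, Yu. Tschinkel, Zh. Zhang, \emph{Birational geometry of actions on del Pezzo surfaces}, arXiv:2604.20425.
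\bibitem[DI]{DI} I. Dolgachev, V. Iskovskikh, \emph{Finite subgroups of the plane Cremona group}, Progr. Math. 269 (2009).
\bibitem[Du]{Du} A. Duncan, \emph{Equivariant unirationality of del Pezzo surfaces of degree 3 and 4}, Eur. J. Math. 2 (2016).
\bibitem[HM]{HM} C. Hacon, J. McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. 22 (2013).
\bibitem[Is]{Is} V. Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys 51 (1996).
\bibitem[KS]{KS} J. Koll\'ar, E. Szab\'o, \emph{Fixed points of group actions and rational maps}, appendix to a paper of Z. Reichstein and B. Youssin, Canad. J. Math. 52 (2000).
\bibitem[KT]{KT} A. Kresch, Yu. Tschinkel, \emph{Linearizability notions in equivariant birational geometry}, arXiv:2606.10965.
\bibitem[PSY]{PSY} A. Pinardin, A. Sarikyan, E. Yasinsky, \emph{Linearization problem for finite subgroups of the plane Cremona group}, arXiv:2412.12022.
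\bibitem[Pr]{Pr} Yu. Prokhorov, \emph{On stable conjugacy of finite subgroups of the plane Cremona group, II}, Michigan Math. J. 64 (2015).
\bibitem[Sa]{Sa} V. Sarkisov, \emph{On conic bundle structures}, Math. USSR-Izv. 20 (1983).
\bibitem[Sk]{Sk} A. Skorobogatov, \emph{Descent on fibrations over the projective line}, Amer. J. Math. 118 (1996).
\bibitem[St]{St} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).
\bibitem[TZ]{TZ} Yu. Tschinkel, Zh. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.
\bibitem[Zh]{Zh} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).
\end{thebibliography}
\end{document}
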